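\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\La}{\Lambda}

\title[Discrete maximal functions along sets of bounded doubling]
{Discrete maximal functions along sets of bounded doubling\\ and applications to ergodic theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the maximal inequality for polynomial ergodic averages holds on $L^p$, $1<p\le\infty$, when cubes are replaced by an arbitrary increasing sequence of finite sets of bounded doubling in a torsion-free abelian group. The constant depends only on $p$, the degree and the doubling constant. Under a quantitative F{\o}lner condition we also obtain variational estimates and pointwise convergence.
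\end{abstract}

\maketitle

\section{Introduction}

Bourgain \cite{B} proved that ergodic averages along an integer polynomial converge almost everywhere for functions in $L^p$, $p>1$. The case $p=1$ is false \cite{BM}. Mirek and Trojan \cite{MT} treated polynomial mappings averaged over the cubes $\{1,\dots,N\}^k$. They bounded the $r$-variation on $L^p$ for $r>\max\{p,p'\}$, uniformly in the coefficients. The range $r>2$ was reached by Mirek, Stein and Trojan \cite{MST}. Mirek, Stein and Zorin-Kranich \cite{MSZ} proved the endpoint jump inequality for the dilates of a fixed convex body. Maximal and oscillation inequalities for boxes with sides parallel to the axes were recently obtained in \cite{HKL}.

In all these results one averages over convex subsets of a fixed lattice. Linear averages need no such geometry. By Tempelman's theorem \cite{Te}, their maximal inequality holds for all finite sets satisfying
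\begin{equation}\label{T}
\emptyset\ne\Phi_1\subseteq\Phi_2\subseteq\dots,\qquad |\Phi_N-\Phi_N|\le K|\Phi_N|. \tag{T}
\end{equation}
In this article we bring the polynomial theory to this generality.

Let $G$ be a torsion-free abelian group and let $\Phi_N\subseteq G$ satisfy \eqref{T}. Let an abelian group $G'$ act on a $\sigma$-finite measure space $X$ by measure preserving transformations $T^g$. Let $\calP:G\to G'$ be a polynomial mapping of degree at most $d$, meaning that its differences of order $d+1$ vanish. Put
$$
A_Nf(x)=\frac1{|\Phi_N|}\sum_{n\in\Phi_N}f\big(T^{\calP(n)}x\big).
$$
Convergence requires some invariance of the sets, even when $\calP$ is linear. Let $u(M,N)$ be the number of values taken by $\lfloor\log_2|\Phi_n|\rfloor$ for $M\le n\le N$. We call the sequence \emph{regular} if
\begin{equation}\label{R}
|(\Phi_N+g)\setminus\Phi_N|\le K2^{-u(M,N)/K}|\Phi_N|\qquad(M\le N,\ g\in\Phi_M-\Phi_M). \tag{R}
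\end{equation}

\begin{maintheorem}\label{A}
Let $1<p<\infty$ and $f\in L^p(X)$. If \eqref{T} and \eqref{R} hold, then $A_Nf$ converges almost everywhere. In particular, every F{\o}lner sequence satisfying \eqref{T} has a subsequence, independent of $\calP$, $X$ and $f$, along which the averages converge almost everywhere.
\end{maintheorem}

The second assertion holds because a sufficiently sparse subsequence of a F{\o}lner sequence is regular. The first follows from an estimate for the seminorm
$$
V_r(a_N:N\in I)=\sup_{N_0<\dots<N_J}\Big(\sum_{j}|a_{N_{j+1}}-a_{N_j}|^r\Big)^{1/r}.
$$

\begin{maintheorem}\label{B}
Assume \eqref{T} and \eqref{R}. Let $1<p<\infty$ and $r>\max\{p,p'\}$. Then
\begin{equation}\label{var}
\|V_r(A_Nf:N\in\NN)\|_{L^p}\le C_{p,r,d,K}\|f\|_{L^p}.
\end{equation}
The same holds for every $r>2$ under the additional assumption
\begin{enumerate}
\item[(C)] each element of the group generated by $\Phi_N-\Phi_N$ which lies in the convex hull of $\Phi_N-\Phi_N$ is a sum of at most $K$ elements of $\Phi_N-\Phi_N$.
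\end{enumerate}
\end{maintheorem}

The main result is the maximal inequality, which needs Tempelman's hypothesis alone.

\begin{maintheorem}\label{C}
Assume \eqref{T}. For every $1<p\le\infty$,
$$
\big\|\sup_N|A_Nf|\big\|_{L^p}\le C_{p,d,K}\|f\|_{L^p}.
$$
\end{maintheorem}

Cubes satisfy \eqref{T}, \eqref{R} and (C). Thus Theorem \ref{B} contains the main theorem of \cite{MT} and its extension to $r>2$. All three conditions also hold for $\Phi_N=\frac1{N!}\ZZ\cap[0,2^N]$, which gives the polynomial ergodic theorem for actions of $\QQ$. To our knowledge the results are new even for the squares and a single transformation. For example, if $1\le a_N\le b_N$ and $a_{N+1}\ge2a_Nb_N$, then Theorem \ref{A} applies to
$$
a_N^{-2}\sum_{0\le m,n<a_N}f\big(T^{(m+b_Nn)^2}x\big).
$$

Three questions remain open here: whether \eqref{R} can be replaced by the plain F{\o}lner property in Theorem \ref{A}, whether (C) is needed for the range $r>2$, and whether $G$ may have torsion. We do not treat jump inequalities. For other recent directions see \cite{LL} on function fields and \cite{So} on nilpotent actions.

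By Freiman's theorem each $\Phi_N$ is dense in a generalized arithmetic progression. The generators of this progression may change with every $N$, so there is no fixed set of major arcs and there are no fixed Gaussian sums. Our proof has three parts.

In Section \ref{s3} we build a Littlewood--Paley theory for convex sets in a refining sequence of lattices. Its main ingredient is a counter, defined through subgroups, which moves whenever the Gaussian sum does. It is transferred to the lattice by the Ionescu--Wainger theorem, in the adelic manner of Tao \cite{Ta}, and by the sampling principle of \cite{MSW}. The two ranges are joined by the Rademacher--Menshov inequality, as in \cite{MT,MST}.

In Section \ref{s4} we show that every sequence satisfying \eqref{T} is dominated by measures built from such convex sets in a bounded number of stages. We then pass through the stages by the bootstrapping argument of Nagel, Stein and Wainger \cite{NSW}, in the almost orthogonal form due to Carbery \cite{Ca}. Theorem \ref{B} is proved in Section \ref{s5}.

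\subsection{Notation}
We write $e(t)=e^{2\pi it}$, and $\|t\|_\TT$ for the distance from $t$ to $\ZZ$. Discrete groups carry counting measure. The constants $C$, $c$ and those implied by $\lesssim$ may depend on the exponents, the degree, the dimensions of the parameter spaces and the parameters $K$, $A$, $t$, $\epsilon$. They never depend on the lattices, the bodies, the coefficients, the target dimension $d_0$ or the length of a sequence.

\section{Preliminaries}

\subsection{Variational norm}
We use the Rademacher--Menshov inequality \cite[Lemma 1]{MT}
\begin{equation}\label{RM}
V_2(a_j:0\le j\le2^s)\le\sqrt2\sum_{l=0}^s\Big(\sum_{0\le j<2^{s-l}}|a_{(j+1)2^l}-a_{j2^l}|^2\Big)^{1/2}.
\end{equation}
If the index set is cut into intervals $I_i$ with first elements $N_i$, then for $r\ge2$
\begin{equation}\label{split}
V_r(a_N)\lesssim V_r(a_{N_i}:i\ge0)+\Big(\sum_iV_r(a_N:N\in I_i)^2\Big)^{1/2}.
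\end{equation}

\subsection{Lifting}
By Calder\'on's transference principle, $L^p$ inequalities for convolutions with summable kernels on a lattice, vector-valued ones included, pass to every measure preserving action of that lattice. In particular they pass through homomorphisms, as in the lifting lemma of \cite{MT}.

In Theorems \ref{B} and \ref{C} it suffices to consider finitely many $N$. Then we may assume that $G$ is a lattice and, after a translation, that $0\in\Phi_1$. By Newton's formula $\calP$ is a homomorphic image of an integer-valued polynomial mapping. So it is enough to study the operators
$$
M_\nu f(x)=\int f(x-\calP(y))\,d\nu(y),\qquad f\in L^p(\QQ^{d_0}).
$$
Here $\QQ^{d_0}$ is discrete, $\nu$ is a finitely supported measure on a finite dimensional rational vector space, and $\calP$ has rational coefficients and degree at most $d$.

\subsection{Lattices}
A \emph{body} is a compact symmetric convex set with nonempty interior. Let $\La$ be a lattice of full rank and $B$ a body in an $m$-dimensional space $V$. A covering argument gives $|\La\cap(x+CB)|\lesssim|\La\cap B|$. By John's theorem and reduction theory, there are a \emph{reduced basis} $v_1,\dots,v_m$ of $\La$ and lengths $L_l>0$ with
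$$
\textstyle\sum_l[-L_l,L_l]v_l\subseteq B\subseteq C\sum_l[-L_l,L_l]v_l .
$$
We call $(\La,B)$ \emph{$L$-thick} if $\La\cap L^{-1}B$ spans $V$. In that case all $L_l\gtrsim L$, and $\La+\frac m{2L}B=V$. Otherwise some $L_l<L$, so there is a nonzero linear functional which is integer-valued on $\La$ and $O(L)$ on $B$.

Let $(\La,B)$ be $L$-thick and let $\sigma$ be the uniform probability measure on $\La\cap B$. Comparison of sums with integrals gives
\begin{equation}\label{inv}
\|\delta_y*\sigma-\sigma\|_1\lesssim\rho+L^{-1}\qquad(y\in\La\cap\rho B).
\end{equation}
Suppose further that $|g_1|,|g_2|\le1$, that $g_1$ is $q\La$-periodic, and that $g_2$ has Lipschitz constant $R\ge1$ on $2B$ for the norm of $B$. The same comparison gives
\begin{equation}\label{riem}
\int g_1g_2\,d\sigma=\frac1{q^m}\sum_{x\in\La/q\La}g_1(x)\cdot\frac1{|B|}\int_Bg_2+O(qR/L).
\end{equation}

\subsection{Exponential sums}
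We quote two results. The first is Weyl's inequality in several variables, which is the abelian case of \cite[Theorem 8.6]{GT} with its erratum.

\begin{proposition}\label{weyl}
Let $\psi(h)=\sum\psi_\gamma h^\gamma$ be a real polynomial of degree at most $d$ in $n$ variables. There is $C=C(d,n)$ with the following property. If $0<\delta\le1/2$, all $L_l\ge\delta^{-C}$, and the mean of $e(\psi)$ over $\prod_l\{1,\dots,L_l\}$ has modulus at least $\delta$, then there is a positive integer $q\le\delta^{-C}$ with $\|q\psi_\gamma\|_\TT\le\delta^{-C}L^{-\gamma}$ for all $\gamma\ne0$.
\end{proposition}

The second is the Ionescu--Wainger theorem \cite{IW} for canonical fractions. It is due to \cite{KMPWW}, and we use the form stated in \cite{KMSZ}. Fix a smooth real $\eta$ supported in $[-\frac12,\frac12]^D$ and equal to $1$ on $[-\frac14,\frac14]^D$.

\begin{proposition}\label{IW}
Let $n\in\NN$, $\epsilon>0$ and $\varrho=(4nR^{2n})^{-1}$. The multiplier $\sum_\beta\eta((\xi-\beta)/\varrho)$, where $\beta$ runs over the points of $\QQ^D$ with denominator at most $R$, has norm $O_{n,D,\epsilon}(R^\epsilon)$ on $L^{2n}(\ZZ^D)$.
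\end{proposition}

\subsection{Fourier multipliers}
We identify a multiplier with its operator. Fix $r>2$ and let $1<p<\infty$. A finite sequence $(\Delta_i)_{i\ge0}$ of multipliers is \emph{R-bounded} on $L^p$ if $(g_i)\mapsto(\Delta_ig_i)$ is bounded on $L^p(l^2)$. It is \emph{admissible} on $L^p$ with constant $\mathbf A$ if
$$
\Big\|V_r\Big(\sum_{i<j}\Delta_ig_i:j\ge0\Big)\Big\|_p\le\mathbf A\Big\|\Big(\sum_i|g_i|^2\Big)^{1/2}\Big\|_p .
$$
The product of an admissible and an R-bounded sequence is admissible. Admissible sequences are R-bounded, by Khintchine's inequality. On $L^2$ every uniformly bounded sequence is R-bounded. If a real sequence is admissible on $L^{p'}$, duality gives
\begin{equation}\label{sq}
\Big\|\Big(\sum_i|\Delta_if|^2\Big)^{1/2}\Big\|_p\le\mathbf A\|f\|_p .
\end{equation}
We say that $(F_i)$ is \emph{of martingale type} if it is R-bounded and $(F_i-F_{i+1})$ is admissible.

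\begin{lemma}\label{rota}
If $\nu_l$ are probability measures on $\RR^n$ or on a finite abelian group, then $F_i=\prod_{l\le i}|\hat\nu_l|^2$ is of martingale type, with constants depending only on $p$ and $r$.
\end{lemma}

\begin{proof}
We use Rota's dilation, see \cite{St}. Let $Y$ be distributed by Haar measure, and let $Y_i$ be $Y$ plus independent steps with laws $\nu_0,\dots,\nu_i$. Let $E_i$ be the conditional expectation given $Y_i,Y_{i+1},\dots$. Then $F_ig(Y)=E[E_i(g(Y))\mid Y]$. The claim follows from the martingale inequalities of Stein, Burkholder and L\'epingle.
\end{proof}

\begin{lemma}\label{real}
Let $\|\cdot\|_i$ be norms on $\RR^n$ with $\|\cdot\|_{i+1}\ge2\|\cdot\|_i$, and let $R\ge2$. There is a smooth real sequence $(\psi_i)$, admissible on each $L^p$ with constant $O(\log R)$, such that $\psi_i(\theta)=1$ whenever $\|\theta\|_i\le R$ and $\|\theta\|_{i+1}\ge1/R$.
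\end{lemma}

\begin{proof}
Choose Euclidean norms $a_i\le\|\cdot\|_i/R$ and $c_i\ge R\|\cdot\|_{i+1}$ comparable to these bounds. Let $\chi$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $\psi_i=\chi(a_i)(1-\chi(2c_i))$. It suffices to treat one residue class of $i$ modulo $b=\lceil2\log_2R\rceil+1$. Let $F_i=\exp(-\sum c_l^2)$, the sum being over $l<i$ in this class. This sum is $O(a_i^2)$, and
$$
\psi_i=(F_i-F_{i+b})\cdot\frac{\chi(a_i)}{F_i}\cdot\frac{1-\chi(2c_i)}{1-\exp(-c_i^2)} .
$$
The first factor is admissible by Lemma \ref{rota}. The second is uniformly Schwartz in coordinates orthonormal for $a_i$. Its kernel is thus dominated by that of $C\sum_{j\ge0}2^{-j}\exp(-4^j\sum_{l\le i}a_l^2)$, so it is R-bounded by Lemma \ref{rota}. The third factor is $1$ plus a function of the same kind for $c_i$.
\end{proof}

On the dual of a finite abelian group, a \emph{filtration} is the sequence of indicators of a decreasing sequence of subgroups. Products of filtrations are filtrations, and Lemma \ref{rota} applies to them. The next lemma is in the spirit of the analyticity arguments of Stein \cite{St} and Pisier \cite{Pi}.

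\begin{lemma}\label{prod}
There is $c_0=c_0(p)>0$ with the following property. Let $w_\ell\le w_{\ell,a}$ be finitely many filtrations, and let $c_{\ell,a}\in\mathbb C$ satisfy $\sum_a|c_{\ell,a}|\le c_0$ for each $\ell$. Then
$$
F=\prod_\ell\Big(w_\ell+\sum_ac_{\ell,a}(w_{\ell,a}-w_\ell)\Big)
$$
is of martingale type on $L^p$, with constants depending only on $p$ and $r$.
\end{lemma}

\begin{proof}
By convexity we may take $F=\prod_\ell(w_\ell+z_\ell(w_\ell'-w_\ell))$ with $w'_\ell\ge w_\ell$, $z_\ell=c_0e(t_\ell)$ and $|t_\ell|\le1$. Regard the $z_\ell$ as variables.

If all $z_\ell\in[0,1]$, then $F$ is a convex combination of filtrations, and the conclusion holds for every exponent. Let $F^*$ correspond to $z_\ell=1/2$. If all $|z_\ell|\le1/2$, then $|F_i|\le F_i^*$. Moreover $F_{i+1}\ne F_i$ forces $F^*_{i+1}\le F_i^*/2$. Hence $|F_i-F_{i+1}|\le4(F_i^*-F^*_{i+1})$, and the conclusion holds on $L^2$.

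Write $1/p=(1-\tau)/p_0+\tau/2$ with $1<p_0<\infty$ and $0<\tau<1$. On the strip $0\le\Re\zeta\le1$ put $z_\ell(\zeta)=c_0e(t_\ell\tan\zeta/\tan\tau)$. These functions are positive for $\Re\zeta=0$, and bounded by $1/2$ if $c_0$ is small. Stein's interpolation theorem at $\zeta=\tau$ finishes the proof.
\end{proof}

\section{Approximating multipliers}\label{s3}

Let $V=V^0\oplus V^1$ be a real vector space of dimension $m$. A \emph{scale} consists of full lattices $\La_0\subseteq\dots\subseteq\La_J$ and bodies $B^0\subseteq V^0$, $B_i^1\subseteq V^1$ such that
$$
2B_i^1\subseteq B_{i+1}^1,\qquad(\La_i,\,2^{-i}B^0+B_i^1)\text{ is $1$-thick}.
$$
The summands $V^0,V^1$ may be zero or irrational. Restricting $i$ to an arithmetic progression gives a scale again. Put $B_i=B^0+B_i^1$. For $l=\lfloor i/2\rfloor$ we have $2^{-l}B_i\supseteq2^{-l}B^0+B_l^1$, so $(\La_i,B_i)$ is $2^l$-thick. Let $\sigma_i$ be the uniform probability measure on $\La_i\cap B_i$. For a parameter $A\ge1$ let
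$$
S_i=\La_{i+1}\cap A(2^{-i}B^0+B^1_{i+1}).
$$

Let $H_i=\bigoplus_{j=1}^d\operatorname{Sym}^j\La_i$, $H=H_J$, and $\calQ(x)=(x,x^2,\dots,x^d)$. Each of our polynomial mappings has the form $\calP(0)+L\calQ$ for a homomorphism $L:H\to\QQ^{d_0}$. A character of $H$ is a tuple $\xi=(\xi_1,\dots,\xi_d)$, where $\xi_j$ is a symmetric $j$-linear form on $\La_J$ with values in $\TT$. We define
\begin{gather*}
\mm_i(\xi,y)=\int e\big(\xi\cdot\calQ(x+y)\big)\,d\sigma_i(x),\\
\omega_i(\xi)=|\mm_{i+1}(\xi,0)-\mm_i(\xi,0)|+\max_{y\in S_i}|\mm_i(\xi,y)-\mm_i(\xi,0)|\qquad(0\le i<J).
\end{gather*}

\subsection{Critical frequencies}
A \emph{tail} of $\xi$ is a tuple $(\xi_j,\dots,\xi_d)$. When we work with a tail, $H_i$ denotes the sum of the corresponding symmetric powers. For a tuple $\theta$ of real symmetric forms on $V$, let $|\theta|_i$ be the largest modulus of their values with all arguments in $B^0\cup B_i^1$. Let $\theta^0$ be obtained by projecting all arguments to $V^0$, and let $\theta^1=\theta-\theta^0$. Then
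\begin{equation}\label{lac}
|\theta|_i=\max\{|\theta^0|_0,|\theta^1|_i\},\qquad|\theta^1|_{i+1}\ge2|\theta^1|_i .
\end{equation}
The monomials $v^\gamma$ in a reduced basis of $(\La_i,B_i)$ form a basis of $H_i$, and
\begin{equation}\label{coord}
|\theta|_i\simeq\max_\gamma L^\gamma|\theta(v^\gamma)|,\qquad L^\gamma\gtrsim2^{i/2}.
\end{equation}
For a character $\beta$ of finite order, let $q_i(\beta)$ be the order of its restriction to $H_i$. A subgroup $Z\subseteq\La_i$ is \emph{null for $\beta$ on $\La_i$} if each form of $\beta$ vanishes when one argument is in $Z$ and the others are in $\La_i$.

A representation of a tail as $\beta+\theta$ is \emph{$R$-major at $i$} if $q_i(\beta)\le R$ and $|\theta|_i\le R$. It is then $R$-major at all earlier indices. By \eqref{coord} it is unique when $i\ge C\log R$. It is \emph{stable} if in addition $|\theta^1|_{i+1}\le1/R$ and
\begin{equation}\label{stab}
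\La_{i+1}=\La_i+Z\quad\text{for some $Z$ which is null for $\beta$ on }\La_{i+1}.
\end{equation}
Note that \eqref{stab} implies $q_{i+1}(\beta)=q_i(\beta)$. We call $i$ \emph{$R$-critical for $\xi$} if some tail of $\xi$ has an $R$-major representation at $i$ which is not stable.

\begin{lemma}\label{crit}
If $R\ge2$, $i\ge C\log R$ and $i$ is not $R$-critical for $\xi$, then $\omega_i(\xi)\lesssim R^{-c}$.
\end{lemma}

\begin{proof}
Let $\delta=R^{-c}$ with $c$ small. We may suppose that $R$ is large, and that one of the sums defining $\omega_i$ has modulus at least $\delta$. By \eqref{inv} we can average this sum over the translates by $\sum h_lv_l$, $1\le h_l\le c\delta L_l$. So there is $y\in\La_{i+1}\cap CB_{i+1}$ for which the mean of $e(\xi\cdot\calQ(y+\sum h_lv_l))$ has modulus at least $\delta/2$. By Proposition \ref{weyl} and \eqref{coord}, each of the $j$-linear forms
\begin{equation}\label{shift}
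\xi_j+\sum_{l>j}\binom lj\xi_l(y,\dots,y,\,\cdot\,)
\end{equation}
has a $\delta^{-C}$-major representation at $i$.

Suppose that the tail $(\xi_l)_{l>j}=\beta+\theta$ is $\delta^{-C}$-major at $i$. It is stable, so $q_{i+1}(\beta)$ and $|\theta|_{i+1}$ are at most $\delta^{-C}$. Hence the sum over $l$ in \eqref{shift} is $\delta^{-C'}$-major at $i$. With a larger $C'$, so is the tail $(\xi_l)_{l\ge j}$. After $d$ steps we find that $\xi=\beta+\theta$ is $R$-major at $i$, and therefore stable.

In each sum defining $\omega_i$ we may now discard $\theta^1$ at the cost $O(1/R)$. We may also discard the translation by $y\in S_i$ in $\theta^0$, at the cost $O(R2^{-i})$. By \eqref{stab}, the periodic function $e(\beta\cdot\calQ)$ has the same mean on every coset of $\La_i$ in $\La_{i+1}$. By \eqref{riem}, all the sums equal this mean times the mean of $e(\theta^0\cdot\calQ)$ over $B^0$, up to $O(R^{-1}+R^22^{-i/2})$.
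\end{proof}

The critical indices of a polynomial family of frequencies hardly depend on the parameter.

\begin{lemma}\label{rigid}
Let $\zeta:\ZZ^n\to\hat H$ be a polynomial mapping of degree at most $d$, let $\mathcal D\subseteq\ZZ^n$ be a box, and let $R\ge2$. There is a set of at most $R^C$ indices which contains all $R$-critical indices for $\zeta(h)$, for all $h\in\mathcal D$ outside a subset of density at most $d/R$.
\end{lemma}

\begin{proof}
We treat each tail separately. Fix the coordinates in which $\mathcal D$ has side less than $R^{C_0}$, where $C_0$ is large. This cuts $\mathcal D$ into at most $R^{nC_0}$ boxes, so we may assume that all sides are at least $R^{C_0}$.

Let $i^*$ be the largest index at which $\zeta(h)$ has an $R$-major representation for a proportion at least $1/R$ of the $h$. If there is none, we are done. Outside a set of density $1/R$, no critical index exceeds $i^*$. We may thus assume $i^*\ge C\log R$.

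Take a reduced basis at $i^*$. For some $q\le R$, a proportion $R^{-2}$ of the $h$ satisfy $\|q\zeta(h)(v^\gamma)\|_\TT\lesssim R^2L^{-\gamma}$ for all $\gamma$. Fix $\gamma$ and put $U=\lfloor cL^\gamma/R^2\rfloor$. The mean of $e((a-a')q\zeta(h)(v^\gamma))$ over $1\le a,a'\le U$ is nonnegative for every $h$, and it is at least $1/2$ for the $h$ just described. Apply Proposition \ref{weyl} in the variables $(a,a',h)$. It gives $q'\le R^C$ with $\|q'q\zeta(h)(v^\gamma)\|_\TT\le R^CL^{-\gamma}$ for \emph{all} $h\in\mathcal D$. Hence there is a single $Q\le R^C$ such that every $\zeta(h)$ equals $\beta+\theta$ with $q_{i^*}(\beta)\mid Q$ and $|\theta|_{i^*}\le R^C$.

Let $C'\log R\le i\le i^*-C'\log R$. By uniqueness, an $R$-major representation at $i$ must be this one. By \eqref{lac} it has $|\theta^1|_{i+1}\le1/R$. Condition \eqref{stab} holds with $Z=\La_{i+1}\cap Q\La_{i^*}$, unless $\La_i$ and $\La_{i+1}$ have different images in $\La_{i^*}/Q\La_{i^*}$. That happens for at most $m\log_2Q$ indices, and these do not depend on $h$.
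\end{proof}

\subsection{$L^p$-theory}

\begin{theorem}\label{LP}
Let $1<p_0\le2$ and $\epsilon>0$. For each $s\in\NN$ there are smooth real functions $\Delta^s_i$ on $\hat H$, $0\le i<J$, such that $\Delta_i^s(\xi)=1$ whenever $\omega_i(\xi)\ge2^{-s}$ or $i\le s$. The sequence $(\Delta^s_i)_i$ is admissible on $L^p(H)$, for $p_0\le p\le p_0'$, with constant $O(2^{\epsilon s})$.
\end{theorem}

\begin{proof}
Let $R=2^{Cs}$ with $C$ a large integer. We construct, for each of the $d$ tails, a sequence with constant $O(R^\epsilon)$ for every $\epsilon>0$. It will equal $1$ for $i\le C\log R$, and also wherever that tail has an unstable $R$-major representation at $i$. If these sequences are $\Delta^{(1)},\dots,\Delta^{(d)}$, then $1-\prod_j(1-\Delta^{(j)})$ has the required properties, by Lemma \ref{crit}. So fix a tail.

\smallskip\noindent\textbf{The counter.}
Let $\KK$ be a finite quotient of $H$. For $\beta\in\hat\KK$ and a prime $\ell$, let $\beta_\ell$ be the $\ell$-primary part of $\beta$. Fix $e\ge1$ and put $\La_{J+1}=V$. For $i\le M\le J+1$ define
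$$
Z_{i,M}=\La_i\cap\ell^e\La_M,\qquad[\La_i:Z_{i,M}]=\ell^{n(i,M)}.
$$
The number $n(i,M)$ is nondecreasing in $i$, and it decreases from $me$ to $0$ as $M$ grows. For $0\le u\le me$, let $M(i,u)$ be the least $M\ge i$ with $n(i,M)\le u$, and put $Z_i^u=Z_{i,M(i,u)}$. These groups increase with $i$, decrease with $u$, and contain $\ell^e\La_i$. Hence the indicators $w_i^{e,u}$ of the sets
$$
\{\beta\in\hat\KK:Z_i^u\text{ is null for $\beta_\ell$ on }\La_i\}
$$
form a filtration. If $\ell^e$ exactly divides $q_i(\beta)$, let $u_{\ell,i}(\beta)\in[1,me]$ be the least $u$ with $w_i^{e,u}(\beta)=1$. Summing over these exact prime power divisors, we define
$$
\mathbf n_i(\beta)=\sum_{\ell^e\|q_i(\beta)}\big(\lceil\log_2(e+1)\rceil,\ e,\ u_{\ell,i}(\beta)\big)\in\ZZ^3 .
$$

We claim that $\mathbf n_i(\beta)=\mathbf n_{i+1}(\beta)$ implies \eqref{stab}. Since $q_i\mid q_{i+1}$, the second coordinate gives $q_i=q_{i+1}$. Then $u_{\ell,i}\le u_{\ell,i+1}$ for each $\ell\mid q_i$, and the third coordinate forces equality. Call the common value $u$, and let $M=M(i+1,u)$. The group $Z_{i,M}$ is null for $\beta_\ell$ on $\La_i$, and it contains $Z_i^{n(i,M)}$. Therefore
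$$
u\le n(i,M)\le n(i+1,M)\le u .
$$
So the injection $\La_i/Z_{i,M}\to\La_{i+1}/Z_{i+1,M}$ is onto. The groups $Z_{i+1,M}$ obtained for different $\ell$ have coprime indices. Their intersection thus satisfies \eqref{stab}, which proves the claim.

For $|z|=z_0$ and $t,t'\in\RR$, consider $F_i=z^{n_1}e(tn_2+t'n_3)$, where $(n_1,n_2,n_3)=\mathbf n_i(\beta)$. This is a product over the primes $\ell$. Let $w_\ell$ and $w'$ be the filtrations given by $\ell\nmid q_i$ and by $\ell^e\nmid q_i$. The event $\{\ell^e\|q_i,\ u_{\ell,i}=u\}$ has indicator $(w^{e,u}-w^{e,u-1})(1-w')$. This is a signed sum of four terms $w-w_\ell$, with filtrations $w\ge w_\ell$. If $z_0=z_0(p,m)$ is small, then $\sum_e4me\,z_0^{\log_2(e+1)}\le c_0$, and Lemma \ref{prod} applies to $F$.

Taking Fourier coefficients in $z,t,t'$, we see that the indicators $P_i^{\mathbf n}$ of $\{\mathbf n_i=\mathbf n\}$ are of martingale type, with constant $O(z_0^{-n_1})$. Let $\mathbf n$ run over the $O(\log^3R)$ triples which can occur when $q_i\le R$. For these, $z_0^{-n_1}$ is at most a fixed power of the number of divisors of $q_i$, so it is $O(R^\epsilon)$. Consequently
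$$
\vartheta_i=\sum_{\mathbf n}P_i^{\mathbf n}\,(P_i^{\mathbf n}-P_{i+1}^{\mathbf n})
$$
is admissible with constant $O(R^\epsilon)$ for every $\epsilon>0$. It equals $1$ if $q_i(\beta)\le R$ and \eqref{stab} fails.

Let $\psi_i$ be given by Lemma \ref{real} for the norms $|\theta^1|_i$. On the group $\GG=(H\otimes\RR)\times\KK$, the sequence
$$
\widetilde\Delta_i(\theta,\beta)=\psi_i(\theta^1)+(1-\psi_i(\theta^1))\,\vartheta_i(\beta)
$$
is admissible on every $L^p$ with constant $O(R^\epsilon)$, independently of $\KK$. It equals $1$ at the unstable $R$-major pairs.

\smallskip\noindent\textbf{Transference.}
Fix an index $i_*$, and identify $H_{i_*}$ with $\ZZ^D$ using the basis in \eqref{coord}. Let $Q=R!$ and $\KK=H/Q\ZZ^D$. Embed $H$ diagonally in $\GG=\RR^D\times\KK$, and normalize Haar measure so that $H$ has covolume $1$. The annihilator of $H$ is $\{(\theta,-\theta):\theta\in Q^{-1}\ZZ^D\}$.

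Given $\varrho>0$ and $\mathcal B\subseteq\hat\KK$, define $\phi$ on $\GG$ by $\hat\phi(\theta,\beta)=\eta(\theta/\varrho)\mathbf 1_{\mathcal B}(\beta)$. Put $\iota f=\sum_{h\in H}f(h)\phi(\cdot-h)$. By Poisson summation, the operator $f\mapsto(\widetilde\Delta_i\iota f)|_H$ has the multiplier
$$
\Delta_i(\xi)=\sum_{\beta+\theta=\xi}\hat\phi(\theta,\beta)\widetilde\Delta_i(\theta,\beta).
$$
Fix an integer $n$ with $2n\ge p_0'$. We use two choices of parameters:
\begin{align*}
\text{(I)}&\quad\mathcal B=\{\beta:q_{i_*}(\beta)\le R\},&&\varrho=(4nR^{2n})^{-1},&&i_*=i_0=\lceil C\log R\rceil,\\
\text{(II)}&\quad\mathcal B=\hat\KK,&&\varrho=(2Q)^{-1},&&i_*=i_1=\lceil CR^2\rceil .
\end{align*}
We set $\Delta_i=1$ for $i<i_0$, which costs $O(\log R)$. We use (I) for $i_0\le i<i_1$ and (II) for $i\ge i_1$, omitting empty ranges. In both cases the sum defining $\Delta_i(\xi)$ has at most one nonzero term. If $C$ is large, \eqref{coord} shows that $\hat\phi=1$ at every pair which is $R$-major at some $i\ge i_*$. So $\Delta_i=1$ where required.

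In case (II), $\|\phi\|_1\lesssim1$ and $\sup_y\sum_{h\in H}|\phi(y-h)|\lesssim1$. The same holds for the kernel with $2\varrho$ in place of $\varrho$, which reproduces functions with spectrum in the support of $\hat\phi$. By Schur's test, both $\iota$ and the restriction of such functions to $H$ are bounded on $L^p$ with values in any Banach space. Admissibility therefore transfers to $H$.

In case (I), let $F$ be a Hilbert space valued Schwartz function with spectrum in the support of $\hat\phi$. The spectrum of $|F|^{2n}$ lies in the set where $|\theta|_\infty\le n\varrho$ and $q_{i_*}(\beta)\le R^{2n}$. This set meets the annihilator of $H$ only at $0$, so
$$
\|F\|_{L^{2n}(\GG)}=\|F|_H\|_{L^{2n}(H)}.
$$
On each coset of $\ZZ^D$, the operator $f\mapsto(\iota f)|_H$ is the one in Proposition \ref{IW}. Hence $\iota$ has norm $O(R^\epsilon)$ on $L^{2n}$, and so on $L^{2n}(l^2)$. We obtain \eqref{sq} and
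$$
\Big\|\sum_{i_0\le i<i_1}\Delta_ig_i\Big\|_p\lesssim R^\epsilon\Big\|\Big(\sum|g_i|^2\Big)^{1/2}\Big\|_p
$$
for $p=2n$. By duality and interpolation, the last inequality holds for $p_0\le p\le p_0'$. Khintchine's inequality and \eqref{RM} turn it into admissibility, at the cost of a factor $\log i_1\lesssim\log R$.
\end{proof}

Put $\Delta^0_i=0$ and $D_i^s=\Delta^s_i-\Delta_i^{s-1}$. Then
\begin{equation}\label{unity}
1=\sum_{s\ge1}D_i^s=\sum_{s\ge1}(\Delta_i^s+\Delta_i^{s-1})D_i^s,\qquad\omega_i\lesssim2^{-s}\text{ where }D_i^s\ne0 .
\end{equation}
By lifting, Theorem \ref{LP} remains true on $\QQ^{d_0}$ after composing all multipliers with $\xi\mapsto\xi\circ L$. So does part (a) below.

\subsection{$L^2$-theory}

\begin{proposition}\label{L2}
Let $b>0$.
\begin{enumerate}
\item[(a)] The sequence $(\omega_i^b)$ is admissible on $L^2$ with constant $O(1)$, and $\sum_i\omega_i^b\lesssim1$.
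\item[(b)] Let $\zeta$ be as in Lemma \ref{rigid}. Let $\tau$ be a probability measure on $\ZZ^n$ bounded by $A$ times the uniform measure on a box. Then, for all $\kappa\in[0,4]$,
$$
\sum_i\min\Big\{\kappa,\int\omega_i(\zeta(h))^b\,d\tau(h)\Big\}\lesssim\kappa^c .
$$
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{unity}, $\omega_i^b=\sum_sD^s_i\cdot O(2^{-bs})$. This gives admissibility if $\epsilon<b$. The bound for the sum follows from \eqref{sq}, applied with $b/2$.

For (b), sum separately over the indices given by Lemma \ref{rigid}, together with $i\le C\log R$, and over the remaining indices. By Lemma \ref{crit} and part (a), the total is $O(\kappa R^C+R^{-cb/2}+R^{-1})$. Now optimize in $R$.
\end{proof}

\section{Maximal theorem}\label{s4}

\subsection{Families of bounded complexity}
We consider finite families $\Gamma$ of finitely supported probability measures on a rational vector space. A family with one member has \emph{complexity} $0$. A family has complexity $t+1$ if it has one of the following forms.
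\begin{enumerate}
\item[(i)] A union of two families of complexity $t$.
\item[(ii)] $\{\rho*\pi_*\nu:\nu\in\Gamma'\}$, where $\Gamma'$ has complexity $t$, $\pi$ is a rational linear map, and $\rho$ is a probability measure with at most $t+1$ atoms.
\item[(iii)] $\{\sigma_i*\nu:0\le i<J,\ \nu\in\Gamma_i\}$, for a scale of dimension at most $t$. Here each $\Gamma_i$ has complexity $t$, contains $\delta_0$, and consists of measures supported in $S_i$, with parameter $A=t+1$.
\end{enumerate}

The maximal inequality is proved together with a second statement: multipliers which are uniformly close have a small maximal difference.

\begin{theorem}\label{fam}
Let $\Gamma$ have complexity $t$.
\begin{enumerate}
\item[(M)] For $1<p\le\infty$ we have $\|\max_{\nu\in\Gamma}|M_\nu f|\|_p\le C_{p,d,t}\|f\|_p$.
\item[(W)] Let $\tau$ be as in Proposition \ref{L2}, and let $\calP(x,h)$ have degree at most $d$. Put
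$$
\mm_\nu(\xi)=\iint e(\xi\cdot\calP(x,h))\,d\nu(x)\,d\tau(h),\qquad\kappa=\max_{\nu,\nu'\in\Gamma}|\mm_\nu-\mm_{\nu'}|.
$$
Then $\|\max_{\nu,\nu'}|(\mm_\nu-\mm_{\nu'})f|\|_2\le C\|\kappa^\alpha\hat f\|_2$, where $C$ and $\alpha\in(0,1]$ depend only on $d,t,n,A$.
\end{enumerate}
\end{theorem}

\begin{proof}
We induct on $t$. One-element families and case (i) are immediate. In case (ii), (M) follows from the triangle inequality. For (W), let $x_1,x_2,\dots$ be the atoms of $\rho$. Apply the hypothesis to $\calP(\pi x+\sum h'_lx_l,h)$, where the new variable $h'$ is the $l$-th unit vector with probability $\rho(x_l)$. Only case (iii) remains.

\smallskip\noindent\textbf{Proof of (W).}
Write $\calP(x,h)=\calP(0,h)+L_h\calQ(x)$. Put $\omega_i^h(\xi)=\omega_i(\xi\circ L_h)$, and note that $\xi\circ L_h$ is polynomial in $h$. Let
$$
O_if=\max_{\nu\in\Gamma_i}|(\mm_{\sigma_i*\nu}-\mm_{\sigma_i})f|,\qquad b_i=\mm_{\sigma_{i+1}}-\mm_{\sigma_i}\quad(i+1<J).
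$$
It suffices to bound $(\sum_i|O_if|^2)^{1/2}$ and $\max_j|\sum_{i<j}b_if|$.

In a reduced basis, $\sigma_i$ is bounded by a constant times the uniform measure on a box. So we can apply (W) for $\Gamma_i$ to $\calP(x+y,h)$, with $y$ distributed by $\sigma_i$, in two ways. Taking $(y,h)$ as the auxiliary variable gives $\|O_if\|_2\lesssim\|\kappa^\alpha\hat f\|_2$. Fixing $h$ and integrating afterwards gives $\|O_if\|_2^2\lesssim\int\|(\omega_i^h)^\alpha\hat f\|_2^2\,d\tau$. Split $\hat f$ according to which weight is smaller. By Proposition \ref{L2}(b),
$$
\sum_i\|O_if\|_2^2\lesssim\int\sum_i\min\Big\{\kappa^{2\alpha},\int(\omega_i^h)^{2\alpha}d\tau\Big\}|\hat f|^2\lesssim\int\kappa^c|\hat f|^2 .
$$

Next, $|b_i|\le\min\{\kappa,\bar\omega_i\}$, where $\bar\omega_i=\int\omega_i^h\,d\tau$. With the convention $0/0=0$, write
$$
b_i=\int(\omega_i^h)^{1/2}\cdot\big((\omega_i^h)^{1/2}b_i/\bar\omega_i\big)\,d\tau .
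$$
Apply Proposition \ref{L2}(a) for each $h$, and then part (b). This yields
$$
\Big\|\max_j\Big|\sum_{i<j}b_if\Big|\Big\|_2^2\lesssim\int\sum_i\frac{|b_i|^2}{\bar\omega_i}|\hat f|^2\le\int\sum_i|b_i||\hat f|^2\lesssim\int\kappa^c|\hat f|^2 .
$$

\smallskip\noindent\textbf{Proof of (M).}
We keep the notation, now without the variable $h$. Statement (W) gives (M) for $p=2$, and hence for $p\ge2$. Suppose (M) holds for some $p_1\le2$. Let $T_ig=O_ig+|b_ig|$, with $b_{J-1}=0$. The map $(g_i)\mapsto(T_ig_i)$ is then bounded on $L^{p_1}(l^\infty)$, by positivity of the averages. It is also bounded on $L^u(l^u)$ for every $u>1$, by (M) for the $\Gamma_i$ and Minkowski's inequality. By interpolation it is bounded on $L^{p_0}(l^2)$ whenever $\frac12\le\frac1{p_0}<\frac12+\frac1{2p_1}$.

By Theorem \ref{LP} and \eqref{sq}, the operator
$$
G_sf=\Big(\sum_i|T_iD_i^sf|^2\Big)^{1/2}
$$
has norm $O(2^{\epsilon s})$ on $L^{p_0}$. By (W) for the $\Gamma_i$ and \eqref{unity}, it has norm $O(2^{(\epsilon-\alpha)s})$ on $L^2$. Let $p_0<p<2$, and take $\epsilon$ small in terms of $p$ and $p_0$. The two identities in \eqref{unity} and admissibility give
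$$
\Big\|\Big(\sum_i|O_if|^2\Big)^{1/2}\Big\|_p+\Big\|\max_j\Big|\sum_{i<j}b_if\Big|\Big\|_p\lesssim\sum_s2^{\epsilon s}\|G_sf\|_p\lesssim\|f\|_p .
$$
So (M) holds for $\frac1p<\frac12+\frac1{2p_1}$. Finitely many iterations reach any $p>1$.
\end{proof}

\subsection{Chains}
A \emph{chain of rank $k$} is a finite sequence of full lattices $\La_N$ and bodies $B_N$ in spaces $V_N$ of dimension at most $k$. It comes with linear maps $V_N\to V_{N+1}$ which send $\La_N$ into $\La_{N+1}$ and $B_N$ into $B_{N+1}$. These maps need not be injective. We are also given a rational linear map from the last space to a space $V$.

Let $\pi_N:V_N\to V$ be the composed maps, and put $\bar\La_N=\pi_N\La_N$ and $\bar B_N=\pi_NB_N$. Let $\lambda_N$ be the image under $\pi_N$ of the uniform probability measure on $\La_N\cap B_N$. We write $\circ$ for the first index and $*$ for the last.

\begin{lemma}\label{frei}
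Let $\Phi_1,\dots,\Phi_*$ satisfy \eqref{T}, with $0\in\Phi_1$. There are a chain of rank $O_K(1)$ with $\pi_N\La_N\subseteq G$, and sets $\widetilde\Phi_N\subseteq\La_N\cap B_N$ compatible with the maps of the chain, such that:
\begin{enumerate}
\item[(a)] $\pi_N:\widetilde\Phi_N\to\Phi_N$ is a bijection whose inverse preserves the relations $x+y=z+w$ and sends $0$ to $0$;
\item[(b)] $B_N$ is the convex hull of $\La_N\cap B_N$, and each point of $\La_N\cap B_N$ is a sum of $O_K(1)$ elements of $\pm\widetilde\Phi_N$.
\end{enumerate}
In particular $|\La_N\cap B_N|\lesssim|\Phi_N|$. Under \textup{(C)} the maps can be taken injective.
\end{lemma}

\begin{proof}
By Ruzsa's form of Freiman's theorem \cite{Ru,TV}, the set $2\Phi_N-2\Phi_N$ contains a generalized arithmetic progression of rank $O_K(1)$ and size $\gtrsim|\Phi_N|$. Ruzsa's covering lemma then gives $k=O_K(1)$, a homomorphism $\phi:\ZZ^k\to G$ and a box $\mathcal D=\prod[-L_l,L_l]$, $L_l\in\NN$, with the following property. The set $P=\phi(\ZZ^k\cap\mathcal D)$ contains $\Phi_N$, and each of its elements is a sum of at most $C_0=C_0(K)\ge2$ elements of $\pm\Phi_N$.

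We use a version of the universal ambient group of \cite{TV}. Take the free abelian group $\ZZ^{\Phi_N}$. Divide by the relations $\sum c_xx=0$ which hold in $G$ and have $\sum|c_x|\le3C_0$, and then divide by torsion. Call the result $\La_N$. Let $\widetilde\Phi_N$ be the set of generators, and let $B_N$ be the convex hull of $\pm\widetilde\Phi_N$. With the natural maps this is a chain, and (a) holds.

Each $x\in P$ has a well defined lift $\tilde x\in\La_N$, and $x+y=z$ in $P$ implies $\tilde x+\tilde y=\tilde z$. So there is a homomorphism $\psi:\ZZ^k\to\La_N$ with $\psi(a)=\widetilde{\phi(a)}$ on $\ZZ^k\cap\mathcal D$. It is onto, so the rank is at most $k$. Also $B_N\subseteq\psi(\mathcal D)$.

Let $\alpha:\ZZ^{\Phi_N}\to\ZZ^k$ send each $x\in\Phi_N$ to a preimage in $\mathcal D$. Let $\alpha':\ZZ^k\to\ZZ^{\Phi_N}$ send each unit vector to a word of length at most $C_0$ representing its image. If $a\in\ker\psi$, then $\alpha'a$ is a rational combination of the defining relations. The identity $a=(a-\alpha\alpha'a)+\alpha\alpha'a$ now shows that $\ker\psi$ is spanned over $\QQ$ by its integer points in $3C_0\mathcal D$.

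Rounding along these vectors, we see that every lattice point of $\psi(\mathcal D)$ is the image of an integer point of $(1+3kC_0)\mathcal D$. Such a point is a sum of $1+3kC_0$ integer points of $\mathcal D$. This proves (b). The cardinality bound follows from (a), (b) and the Pl\"unnecke--Ruzsa inequalities.

Under (C), take instead the group generated by $\Phi_N$, which has rank at most $k$, and the convex hull of $\Phi_N-\Phi_N$.
\end{proof}

\begin{theorem}\label{str}
For every chain of rank $k$ there is a family $\Gamma$ of complexity $C=C(k)$, supported in $\bar\La_*\cap C\bar B_*$, such that each $\lambda_N$ is at most $C\nu$ for some $\nu\in\Gamma$.
\end{theorem}

\begin{proof}
We induct on $k$, the case $k=0$ being trivial. By (i) we may split the indices into boundedly many classes. The spaces $\pi_NV_N$ increase, so we may assume that all $\pi_N$ are onto. Let $m=\dim V\le k$.

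\smallskip\noindent\textbf{Thin chains.}
Suppose that $(\bar\La_*,\bar B_*)$ is not $A$-thick. Then some functional $\varphi\ne0$ takes only $O_A(1)$ values on $\bar\La_*\cap\bar B_*$ and is integer-valued on $\bar\La_*$. Splitting the indices, we may assume that the increasing sets $\varphi\pi_N(\La_N\cap B_N)$ coincide. For each of their values choose a point of $\La_\circ\cap B_\circ$ where it is attained. Let $\rho$ be uniform on the images of these points in $V$.

The intersections of $\La_N$ and $2B_N$ with $\ker\varphi\pi_N$ form a chain of rank $k-1$. Its measures $\lambda'_N$ satisfy $\lambda_N\lesssim\rho*\lambda_N'$. The inductive hypothesis and (ii) give the conclusion, with $C$ depending also on $A$.

\smallskip\noindent\textbf{The inner induction.}
Suppose that a subspace $V^1\subseteq V$ satisfies
\begin{equation}\label{stat}
\bar B_*\subseteq A\bar B_\circ+V^1 .
\end{equation}
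We prove the conclusion with $C=C(k,A)$. This suffices, since \eqref{stat} always holds for $V^1=V$. We induct downwards on $m$ and, for fixed $m$, upwards on $\dim V^1$.

Lift an Auerbach basis for the image of $\bar B_\circ$ in $V/V^1$ to $\bar B_\circ$. This gives a complement $V^0$ and a body $B^0\subseteq V^0$ with $B^0\subseteq C\bar B_\circ$ and $\bar B_*\subseteq\frac12B^0+V^1$. Put $B_N^1=\bar B_N\cap V^1$. Then $\bar B_N$ is comparable to $B^0+B^1_N$, in the sense that each lies in a bounded dilate of the other.

Let $N_0$ be the first $N$ for which $(\bar\La_N,B^0+B_N^1)$ is $2k$-thick. The indices before it, or all indices if there is none, form a thin chain. Let $N_{i+1}$ be the first $N>N_i$ such that
\begin{enumerate}
\item[(a)] the map $V_{N_i}\to V_N$ has rank $m$;
\item[(b)] $(\bar\La_N,2^{-i-1}B^0+B_N^1)$ is $2k$-thick;
\item[(c)] $2B^1_{N_i}\subseteq B_N^1$.
\end{enumerate}
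Let $I_i=[N_i,N_{i+1})$, the last interval running to the end of the chain. The lattices $\bar\La_{N_i}$ and the bodies $B^0$, $B^1_{N_i}$ form a scale. We append to it one more term, $(\frac12\bar\La_*,2B_*^1)$. Let $\sigma_i$ be its measures.

\smallskip\noindent\textbf{Factorization.}
Let $i\ge1$, $N\in I_i$ and $\varrho=2^{1-i}$. By (a), the map $V_{N_{i-1}}\to V_N$ factors through $V$. So $\sigma_{i-1}$ lifts to a measure $\tilde\sigma$ on $\La_N\cap C_1B_N$. Define
$$
B_N'=(C_1+1)B_N\cap\pi_N^{-1}(\varrho B^0+V^1).
$$
The pairs $(\La_N,B_N')$, $N\in I_i$, form a chain, and $\pi_NB'_N$ is comparable to $\varrho B^0+B_N^1$. We claim that its measures satisfy
\begin{equation}\label{fact}
\lambda_N\lesssim\sigma_{i-1}*\lambda_N'.
\end{equation}

Let $m_0=\dim V^0$, $\La=\bar\La_{N_{i-1}}$ and $E=\varrho B^0+B^1_{N_{i-1}}$. By thickness, $\La+\frac14E=V$. So for $z\in\frac12B^0$ the set $z+\frac12E$ contains a lattice translate of $\La\cap\frac14E$. This set lies in $B^0+B^1_{N_{i-1}}$, which is covered by $O(\varrho^{-m_0})$ translates of $\frac18E$. Hence
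\begin{equation}\label{slab}
\sigma_{i-1}(z+\tfrac12\varrho B^0+V^1)\gtrsim\varrho^{m_0}\qquad(z\in\tfrac12B^0).
\end{equation}
Let $z$ run over a maximal subset of $\frac12B^0$ which is $4\varrho$-separated in the norm of $B^0$. By \eqref{slab} we find $\gtrsim\varrho^{-m_0}$ disjoint translates of $B_N'$ by points in the support of $\tilde\sigma$. They lie in $CB_N$, so $|\La_N\cap B_N'|\lesssim\varrho^{m_0}|\La_N\cap B_N|$. On the other hand, \eqref{slab} gives $\tilde\sigma(x+B'_N)\gtrsim\varrho^{m_0}$ for every $x\in\La_N\cap B_N$. These two bounds prove \eqref{fact}.

For $i=0$ we simply put $B_N'=B_N$ and $\varrho=1$.

\smallskip\noindent\textbf{Conclusion.}
We claim that the theorem is already known for each chain $(\La_N,B_N')_{N\in I_i}$, with uniform constants. This is clear if $I_i=\{N_i\}$. Otherwise the last index $N'$ of $I_i$ violates (a), (b) or (c).

If (a) fails, the image of $V_{N_i}$ in $V_{N'}$ has dimension greater than $m$. It has a rational complement $W\subseteq\ker\pi_{N'}$. All $V_N$, $N\in I_i$, map onto $V_{N'}/W$. We apply the inductive hypothesis with this larger target, and push the resulting family forward to $V$.

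If (b) fails, the chain is thin.

If (c) fails, there is a functional $\varphi\ne0$ on $V^1$ whose maximum on $B^1_{N'}$ is less than twice its maximum on $B^1_{N_i}$. The chain then satisfies \eqref{stat} with the smaller space $\ker\varphi\subsetneq V^1$ and a bounded constant. This proves the claim.

Let $\Gamma_i$ be the families obtained in this way, with $\delta_0$ added. For $i\ge1$, the family $\Gamma_i$ is supported in $\bar\La_{N'}\cap C(2^{1-i}B^0+B^1_{N'})$. Restrict the scale to the even or to the odd indices. For each parity of $i$, the family $\{\sigma_{i-1}*\nu:\nu\in\Gamma_i\}$ is then of the form (iii). It is supported in $\bar\La_*\cap C\bar B_*$. By \eqref{fact}, these two families, together with $\Gamma_0$ and the family for the indices before $N_0$, dominate all $\lambda_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{frei}, the uniform measure on $\Phi_N$ is $O(\lambda_N)$ for a chain of rank $O_K(1)$. By Theorem \ref{str}, it is dominated by a member of a single family of complexity $O_K(1)$. Apply Theorem \ref{fam}(M) to $|f|$.
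\end{proof}

\section{Variational theorem}\label{s5}

\begin{proof}[Proof of Theorem \ref{B}]
Take the chain of Lemma \ref{frei}, and let $\nu_N$ be the uniform probability measure on $\widetilde\Phi_N$. By that lemma and \eqref{R},
\begin{equation}\label{reg}
\|\delta_g*\nu_N-\nu_N\|_1\lesssim2^{-u(M,N)/K}
\end{equation}
whenever $g$ is the image in $\La_N$ of a point of $\La_M\cap B_M$. If $u(M,N)\ge u_0$, for a large $u_0=u_0(K)$, then the supports of $\delta_{4g}*\nu_N$ and $\nu_N$ meet, so $2g\in B_N$. In this case $2B_M$ is mapped into $B_N$.

Consider any interval of indices and any rational target $V$ onto which all its spaces $V_N$ map. Let $m=\dim V$. The original problem splits into $O(1)$ such intervals. Let $\mm_N$ be the multiplier of $M_{(\pi_N)_*\nu_N}$, and let $\kappa=\max_{N,N'}|\mm_N-\mm_{N'}|$. We prove by downward induction on $m$ that
\begin{equation}\label{VW}
\|V_r(\mm_Nf)\|_2\lesssim\|\kappa^\alpha\hat f\|_2\qquad(r>2),
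\end{equation}
with some $\alpha>0$.

Let $N_0$ be the first index. Let $N_{i+1}$ be the first $N>N_i$ such that $V_{N_i}\to V_N$ has rank $m$ and $u(N_i,N)\ge u_0$. Define the intervals $I_i$ as before. The pairs $(\bar\La_{N_i},\bar B_{N_i})$, with one term appended as before, form a scale with $V^0=0$. Let $\kappa_i$ be the maximum of $|\mm_N-\mm_{N'}|$ over $N,N'\in I_i\cup\{N_{i+1}\}$.

Let $s\in\NN$ and $i\ge b=\lceil Cs\rceil$. The measure $\sigma_{i-b}$ lifts to $\La_M\cap B_M$ with $M=N_{i-b+1}$, and $u(M,N_i)\ge b$. By \eqref{reg}, for $N\ge N_i$, convolution with $\sigma_{i-b}$ changes $(\pi_N)_*\nu_N$ by at most $2^{-s-2}$ in norm. Hence $\kappa_i\le2\omega+2^{-s-1}$. Here $\omega$ is the function of Section \ref{s3} for the step from $i-b$ to $i+1$, in the scale restricted to a progression of difference $b+1$.

Apply Theorem \ref{LP} to each of these $b+1$ progressions, and use the multiplier $1$ for $i<b$. We find that Theorem \ref{LP} holds with $\kappa_i$ in place of $\omega_i$. Therefore so do \eqref{unity} and Proposition \ref{L2}(a).

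\smallskip\noindent\textbf{Long variations.}
Write $\mm_{N_{i+1}}-\mm_{N_i}=\kappa_i^{1/2}c_i$ with $|c_i|^2\le\kappa_i$. Since $\sum_i\kappa_i\le\kappa^{1/2}\sum_i\kappa_i^{1/2}\lesssim\kappa^{1/2}$, admissibility of $(\kappa_i^{1/2})$ gives
$$
\|V_r(\mm_{N_i}f:i\ge0)\|_2\lesssim\|\kappa^{1/4}\hat f\|_2 .
$$

\smallskip\noindent\textbf{Short variations.}
We have $\sum_i\kappa_i^{2\alpha}\lesssim\kappa^\alpha$. By \eqref{split}, it remains to prove \eqref{VW} on each $I_i$, with $\kappa_i$ in place of $\kappa$. Let $N'$ be the last index of $I_i$. If $V_{N_i}\to V_{N'}$ has rank greater than $m$, we enlarge the target as in the proof of Theorem \ref{str} and use the inductive hypothesis.

Otherwise $u(N_i,N')<u_0$. Within each dyadic range of $|\Phi_N|$, interpolate linearly between the counting measures of consecutive sets, normalize, and parametrize by the total mass. Join consecutive ranges by line segments. This gives a path $\nu(z)$, $0\le z\le1$, through the measures $(\pi_N)_*\nu_N$, $N\in I_i$. It consists of convex combinations of them, and it is $O(1)$-Lipschitz in norm.

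Let $d_{i,l,j}=\nu((j+1)2^{-l})-\nu(j2^{-l})$. By \eqref{RM},
\begin{equation}\label{short}
V_2(\mm_Nf:N\in I_i)\lesssim\sum_{l\ge0}\Big(\sum_{0\le j<2^l}|M_{d_{i,l,j}}f|^2\Big)^{1/2}.
\end{equation}
The squares of the multipliers in the $l$-th term add up to
\begin{equation}\label{dec}
O\big(2^l\min\{2^{-l},\kappa_i\}^2\big)=O\big(2^{-l/2}\kappa_i^{1/2}\big).
\end{equation}
Plancherel's theorem completes the proof of \eqref{VW}.

Thus \eqref{var} holds for $p=2$ and all $r>2$. Theorem \ref{C} gives it for $r=\infty$ and all $1<p\le\infty$. After linearizing the variation, complex interpolation gives the range $r>\max\{p,p'\}$, as in \cite{MT}.

\smallskip\noindent\textbf{The full range.}
Assume (C). The maps of the chain are then injective, so \eqref{short} and \eqref{dec} hold for every $I_i$. Since the sets $\Phi_N$ increase, the measure $\sum_j|d_{i,l,j}|$ is dominated by a bounded multiple of a sum of $O(1)$ measures $(\pi_N)_*\nu_N$.

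By Theorem \ref{C}, any sequence of the operators $\mm_N$ is bounded on $L^p(l^\infty)$, and it is trivially bounded on $L^p(l^p)$. Interpolation and duality show that it is R-bounded for all $1<p<\infty$. Given $p$, choose $p_0$ with $1<p_0<p<p_0'$, and consider
$$
\Big(\sum_i|(\mm_{N_{i+1}}-\mm_{N_i})D_i^sf|^2\Big)^{1/2},\qquad\Big(\sum_{i,j}|M_{d_{i,l,j}}D_i^sf|^2\Big)^{1/2}.
$$
Both operators have norm $O(2^{\epsilon s})$ on $L^{p_0}$ and $L^{p_0'}$. By \eqref{unity} and \eqref{dec}, their norms on $L^2$ are $O(2^{\epsilon s-s})$ and $O(2^{\epsilon s-(s+l)/4})$ respectively. For small $\epsilon$, their norms on $L^p$ are therefore summable in $s$ and $l$, even after multiplication by $2^{\epsilon s}$.

The second identity in \eqref{unity} and admissibility now bound the long variation for every $r>2$. The first identity and \eqref{short} bound the short variations. Inequality \eqref{split} finishes the proof.
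\end{proof}

\end{document}
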